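\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\def\B{\mathbb B}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\O{\mathcal O}
\def\L{\mathcal L}
\def\d{\delta}
\def\g{\gamma}
\def\vp{\varphi}
\def\eps{\varepsilon}
\def\db{\overline\partial}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\la{\lessapprox}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\title[Peak points and the Carath\'eodory metric]
{Peak points and the Carath\'eodory metric of smooth pseudoconvex domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smoothly bounded pseudoconvex domain in $\C^2$ which is not Carath\'eodory
complete, although each of its boundary points has a local holomorphic peak function. Thus
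neither peak points nor the Carath\'eodory metric can be localized. On the other hand, we prove
that on every smoothly bounded pseudoconvex domain in $\C^2$ the quotient of the Carath\'eodory
and Kobayashi metrics is at least $c_\eps d^\eps$ for each $\eps>0,$ where $d$ is the boundary
distance. The example shows that this is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disc, $D$ a bounded domain in $\C^n,$ and $d_D$ the distance to
$\partial D.$ The Carath\'eodory and Kobayashi metrics of $D$ are
$$C_D(z;X)=\sup\{|f'(z)X|:f\in\O(D,\D)\},$$
$$K_D(z;X)=\inf\{|\alpha|:f\in\O(\D,D),\ f(0)=z,\ \alpha f'(0)=X\}.$$
The Sibony and Azukawa metrics lie between them: $C_D\le S_D\le A_D\le K_D.$ The domain is
Carath\'eodory complete if its Carath\'eodory distance is complete; see \cite{JP} for these
notions. We write $\sigma_D$ for the squeezing function. Smooth always means $C^\infty.$

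A point $p\in\partial D$ is a \emph{peak point} if there is $h\in\O(D)\cap C(\overline D)$ with
$h(p)=1$ and $|h|<1$ on $\overline D\setminus\{p\}.$ It is a \emph{local peak point} if it is a
peak point of $D\cap U$ for some neighborhood $U$ of $p.$

Forn{\ae}ss and Nikolov \cite[Theorem 1]{FN} proved that a plurisubharmonic (psh) peak function
$\vp$ at $p$ yields, for $z$ near $p,$
\begin{equation}\label{fn}
K_D(z;X)\ge e^{m\vp(z)}K_{D\cap U}(z;X),
\end{equation}
and the same for $A_D$ (and for $S_D,$ if $\vp$ is $C^2$ near $p$). The Carath\'eodory metric is
not covered. Its localization is a question about bounded holomorphic functions, and is tied to
the old problems on peak points and on Carath\'eodory completeness of smoothly bounded
pseudoconvex domains (see \cite{JP,Noe}).

For such domains the following is known. The metric $C_D$ localizes on strictly pseudoconvex
domains \cite{Gra}. A local peak function which is smooth up to the boundary gives a global one
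(see \cite{HS,Noe}). If $D\subset\C^2$ is of finite type, then all boundary points are peak points
\cite{BF,FS1}, and $C_D$ and $K_D$ are comparable by Catlin's theorem \cite{Cat}. In the negative
direction, Yu \cite{Yu} found in $\C^3$ a psh peak point which is not a local peak point.
Recently Edigarian gave a smooth example which is not even Kobayashi complete \cite{E1}, and a
real-analytic one on which $C_D$ and $K_D$ are not comparable \cite{E2}.

Our purpose is to find out what remains true in $\C^2$ without the finite type assumption.
First, completeness and localization both fail, even when there is no local obstruction.

\begin{thm}\label{ex}
Let $\eps:(0,1)\to(0,1)$ be any function with $\lim_{t\to0}\eps(t)=0.$ There exist a smoothly
bounded pseudoconvex Hartogs domain $D\subset\C^2,$ a point $p\in\partial D,$ and a segment
$I\subset D$ ending transversally at $p,$ with the following properties.

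(i) Every boundary point of $D$ is a local peak point. Moreover, $\C^2$ is covered by two open
half-spaces whose intersections with $D$ are Carath\'eodory complete.

(ii) $D\cap U$ is biholomorphic to a bounded convex domain for some neighborhood $U$ of $p.$

(iii) $I$ has finite $C_D$-length. In particular, $D$ is not Carath\'eodory complete and $p$ is
not a peak point.

(iv) If $X$ is a unit vector along $I,$ then for some $c>0$ and all $z\in I$ near $p,$
$$C_D(z;X)\le d_D(z)^{\eps(d_D(z))-1},\qquad C_{D\cap U}(z;X)\ge c\,d_D(z)^{-1}.$$
\end{thm}

To our knowledge, it was not known whether a smoothly bounded pseudoconvex domain in $\C^2$ can be
Carath\'eodory incomplete, nor whether, in any dimension, a local peak point of such a domain can
fail to be a peak point. By (i), our domain is Kobayashi complete (see \cite{JP}), so the
obstruction differs from that in \cite{E1}.

Second, the loss in (iv) is the worst that can occur.

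\begin{thm}\label{pos}
Let $D\subset\C^2$ be a smoothly bounded pseudoconvex domain. For every $\eps>0$ there is $c>0$
such that
$$C_D(z;X)\ge c\,d_D(z)^\eps K_D(z;X),\quad z\in D,\ X\in\C^2.$$
\end{thm}

In fact, up to the factor $d_D^\eps,$ all four metrics are given by Catlin's explicit expression;
see \eqref{main} below. By Corollary \ref{cor}, no single function of the form $d_D^{o(1)}$ can
replace the powers $d_D^\eps$ for all $D.$
\smallskip

\noindent{\it Remark.} Theorem \ref{pos} is false in $\C^3,$ for the reason exploited in
\cite{FR}. Let $D=\{|z_1z_2|^2+|z_1|^6+|z_2|^6+|z_3|^2<1\},$ $z=(0,0,1-\d)$ and $X=(1,1,0).$
Discs parallel to the first two axes give $C_D(z;X)=O(\d^{-1/6}).$ On any disc centered at $z$
the circular means of $|z_1z_2|^2$ are at most $2\d,$ so $K_D(z;X)\ge(2\d)^{-1/4}.$
\smallskip

A variant of our construction brings Yu's result down to dimension two.

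\begin{proposition}\label{one}
There is a smoothly bounded pseudoconvex domain in $\C^2$ which is strictly pseudoconvex except
at one boundary point, and this point is a psh peak point but not a local peak point.
\end{proposition}

Section 4 contains its proof, consequences for the squeezing function, and the sharp substitute
of \eqref{fn} for $C_D$ at local peak points in $\C^n.$ Throughout, $a\ls b$ means $a\le Cb$ with
a uniform constant $C.$

\section{Proof of Theorem \ref{ex}}

The use of Hartogs domains with many small logarithmic poles to constrain bounded holomorphic
functions is due to Sibony \cite{S1}. Smooth versions appear in the counterexamples to uniform
estimates for $\db$ in \cite{Ber,FS2}. Here we use one row of truncated poles for each dyadic
boundary distance, and we place it beyond one of the two ends of a very flat segment. Either end
affects the whole segment, whereas a small neighborhood of a point sees at most one end.
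\smallskip

{\it The domain.} For an increasing sequence $(n_k)$ of positive integers, set
$$x_j=\sum_{k\ge1}2^{-k-1}\frac{n_k}{n_k+j},\qquad g_j=x_j-x_{j+1},\qquad
a_j=\frac1{\lceil e^{10/x_j}\rceil}.$$
Then $1/2>x_j\searrow0,$ $g_j$ decreases, $j^2g_j$ increases, and $g_j\le x_{j+1}/j.$ Since
$x_j\ge2^{-k-2}$ for $j\le n_k,$ the nonincreasing sequence $(a_j)$ can be made to tend to $0$ as
slowly as we wish. We require that, for large $j,$
\begin{equation}\label{slow}
a_j\ge j^{-1/12},\qquad a_{2j}^6\ge9\sup\{\eps(t):t\le2^{-j/2}\}.
\end{equation}
Then $1/x_{j+1}-1/x_j\le1/(jx_j)\to0,$ so $a_{j+1}/a_j\to1.$ Put
$$c_j=a_j^32^{-j},\qquad L_j=a_j^4j,\qquad M_j=L_j/g_j,\qquad s_j=L_j2^{-j}.$$
Note that $c_j$ is rational, $j^{2/3}\le L_j\le j,$ $M_j\ls j^3,$ and $s_{j+1}/s_j\to1/2.$ From
now on $j\ge j_0,$ where $j_0$ is large and fixed.

Let $\kappa_j=\pm1$ be signs; they are arbitrary until the last step of the proof. Fix a smooth
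convex function $\Theta$ with $\Theta(t)=0$ for $t\le-1$ and $\Theta(t)=t$ for $t\ge1.$ Define
on $\C$
$$q_j(z)=1-e^{M_j(\kappa_jz-1-x_j)},\qquad u_j=\Theta(\log|q_j|+a_jj)-a_jj.$$
The function $u_j$ is smooth and subharmonic, and
\begin{equation}\label{uj}
\max\{\log|q_j|,-a_jj\}\le u_j\le\log(1+|1-q_j|).
\end{equation}
Moreover, $u_j=\log|q_j|$ where $|q_j|\ge1/2,$ and $u_j=-a_jj$ at the zeros of $q_j.$ On a compact
set, $|u_j|\ls j^3,$ and the derivatives of $u_j$ of order $m\ge1$ are
$O((M_je^{a_jj})^m)=e^{o(j)}.$ Hence
$$u=\sum_{j\ge j_0}c_ju_j$$
is smooth and subharmonic on $\C.$ Write $u=u^++u^-$ according to the sign of $\kappa_j.$ Since
$M_jx_j\ge L_j,$ the function $u^+$ is harmonic for $\Re z<1$ and $u^-$ is harmonic for
$\Re z>-1.$

Choose a smooth function $\beta$ on $\mathbb R$ with $\beta=0$ on $(-\infty,0],$ $\beta''>0$ on
$(0,\infty),$ and $\beta(2x_j)\le2^{-j-1}$ for all $j\ge j_0.$ The function
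$$\psi(z)=\beta(\Re z-1)+\beta(-\Re z-1)+\beta(\Im z)+\beta(-\Im z)$$
is convex, vanishes exactly on $J=[-1,1],$ and is strictly subharmonic off $J.$ For a continuous
function $v$ on $\{\psi\le1\},$ set
$$D_v=\{(z,w):|w|^2e^{2v(z)}+\psi(z)<1\},$$
and let $D=D_u.$ For $v\in\{u,u^+,u^-\}$ the defining function of $D_v$ is smooth and psh, it is
strictly psh for $z\notin J,$ and its gradient does not vanish on $\partial D_v.$ So $D_v$ is a
smoothly bounded pseudoconvex domain, strictly pseudoconvex at the boundary points with
$z\notin J.$ Put
$$\vp_0=-\tfrac12\log(1-\psi),\qquad p_t=(0,e^{-u(0)-t}),\qquad p=p_0,\qquad
I=\{p_t:0<t\le1\}.$$
Then $d_D(p_t)$ is comparable to $t.$

Near $0$ we have $u=\Re H_0$ with $H_0$ holomorphic. In the coordinates $z$ and
$\zeta=\log w+H_0(z),$ the domain $D$ is given near $p$ by the convex inequality
$\Re\zeta+\vp_0(z)<0.$ This proves (ii). The function $e^\zeta,$ composed with automorphisms of
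$\D,$ gives the second inequality in (iv).
\smallskip

{\it Derivatives of high order.} Let $F$ be holomorphic, with $|F|\le1,$ on
$$\tilde D=\{(z,\zeta):(z,e^\zeta)\in D\}=\{\Re\zeta+u(z)+\vp_0(z)<0\}.$$
Fix $z_0\in J$ and set $\phi(s)=F(z_0,-u(z_0)-s)$ for $s>0.$ We claim that, for large $j,$
\begin{equation}\label{high}
\frac{s^m}{m!}|\phi^{(m)}(s)|\ls j\,e^{-a_j^2m/3},\qquad s_j/3\le s\le s_j,\quad1\le m\le L_j,
\end{equation}
uniformly in $F.$

Replacing $z$ by $-z$ if necessary, we assume that $\kappa_j=1.$ Write $a=a_j.$ Choose
$y\in[x_j/2,x_j]$ such that $M_jy$ is an odd multiple of $\pi,$ and consider the closed rectangle
$$W=\{z_0-x_j\le\Re z\le1+x_j+g_j/2,\ |\Im z|\le y\}.$$
On $W$ we have $\vp_0\le\psi\le2^{-j}.$

If $i<j,$ then $\kappa_i\Re z-1-x_i\le-g_i/2$ on $W,$ so $|1-q_i|\le e^{-L_i/2}$ there. Hence
$\sum_{i<j}c_iu_i=\Re H$ for a function $H$ holomorphic near $W.$

If $i\ge j,$ then $\kappa_i\Re z-1-x_i\le(i-j+1)g_j$ on $W,$ and $M_ig_j\le(i/j)^3L_j.$ By
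\eqref{uj}, $u_i\le2(i-j+1)^4L_j$ on $W,$ while $u_i(z_0)\ge-1.$ Also $c_i\le2^{j-i}c_j$ and
$2^{-j}\le c_jL_j=a^3s_j.$ Therefore
$$r(z):=2^{-j}+\sum_{i\ge j}c_i(u_i(z)-u_i(z_0))\le Ca^3s,\qquad z\in W.$$
At a zero of $q_j$ in $W$ we have $c_ju_j=-s_j,$ and hence $r\le-s/2.$

Put $\zeta(z)=-u(z_0)-s+H(z_0)-H(z).$ Then
$$\Re\zeta(z)+u(z)+2^{-j}=r(z)-s,\qquad z\in W.$$
So the disc in the $\zeta$-direction with center $(z,\zeta(z))$ and radius $(1-Ca^3)s$ lies in
$\tilde D;$ at the zeros of $q_j$ we may take the radius $3s/2.$ By the Cauchy inequalities, the
holomorphic function
$$f(z)=\frac{s^m}{m!}\frac{\partial^mF}{\partial\zeta^m}(z,\zeta(z))$$
satisfies
$$|f|\le e^{2Ca^3m}\ \mbox{ on }W,\qquad|f|\le(2/3)^m\ \mbox{ on }W\cap\{q_j=0\}.$$

To carry this smallness to $z_0,$ let
$$Q(z)=\exp\bigl(a^2m(e^{\pi(z-z_0)/(2y)}-1)\bigr).$$
Then $Q(z_0)=1,$ and $|Q|\le e^{am}$ on $W$ because $e^{3\pi/x_j}\le1/a.$ On the two horizontal
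sides and on the left side of $W$ we have $|Q|\le e^{-a^2m/2}$ and $|q_j|\ge1/2.$ On the right
side, $|q_j|\ge e^{L_j/2}-1\gs e^{m/2}.$ The function $q_j$ has at most $M_j$ zeros in $W,$ and
$|q_j'|=M_j$ at each of them. These zeros and $\partial W$ are at distance at least $x_j/2$ from
$z_0.$ Applying the residue theorem to $fQ/((z-z_0)q_j)$ on $W,$ we get
$$|f(z_0)|\ls x_j^{-1}\Bigl(e^{2Ca^3m-a^2m/2}+e^{2Ca^3m+am-m/2}+e^{am}(2/3)^m\Bigr).$$
Since $a$ is small and $x_j^{-1}\le j,$ this proves \eqref{high}.
\smallskip

{\it Proof of (iii) and (iv).} Let $t>0$ be small, and set
$$k=\lfloor\log_2(1/t)\rfloor,\qquad b=a_{2k},\qquad m=\lfloor b^4k/2\rfloor.$$
Every $s\in[t,\sqrt t]$ belongs to an interval $[s_j/3,s_j]$ with $k/2\le j\le2k.$ For such $j$
we have $a_j\ge b$ and $m\le L_j.$ Thus \eqref{high} gives
$$|\phi^{(m)}(s)|\ls m!\,s^{-m}k\,e^{-b^6k/6},\qquad t\le s\le\sqrt t.$$
The Cauchy inequalities on the disc of radius $\sqrt t-t$ give
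$|\phi^{(i)}(\sqrt t)|\ls i!\,t^{-i/2}$ for $i\le m.$ Taylor's formula for $\phi'$ at $\sqrt t$
now yields
$$|\phi'(t)|\ls\frac{m^2}{\sqrt t}+\int_t^{\sqrt t}\frac{s^{m-2}|\phi^{(m)}(s)|}{(m-2)!}\,ds
\ls\frac{k^2}{\sqrt t}+\frac{k^3}te^{-b^6k/6}.$$
By \eqref{slow}, $b^6k\ge\sqrt{k/2}.$ Taking $z_0=0,$ we conclude that
\begin{equation}\label{first}
C_D(p_t;(0,1))\ls t^{-1}e^{-b^6k/8}.
\end{equation}
The second condition in \eqref{slow} turns this into the first inequality in (iv).

The right-hand side of \eqref{first} is at most $t^{-1}\exp(-c\sqrt{\log(1/t)}),$ which is
integrable at $0.$ So $I$ has finite length, and $(p_{1/l})$ is a Cauchy sequence for the
Carath\'eodory distance with no limit in $D.$ Any $h\in\O(D,\D)$ maps $I$ to a curve of finite
Poincar\'e length, so $\sup_I|h|<1.$ This proves (iii).
\smallskip

{\it The choice of signs and the proof of (i).} We use Bishop's criterion
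\cite[Theorem II.11.1]{Gam}: a boundary point $q$ of a bounded domain $\Omega$ is a peak point if,
for every neighborhood $V$ of $q,$ there is $f\in\O(\Omega)\cap C(\overline\Omega)$ with $f(q)=1,$
$|f|\le3,$ and $|f|\le1/2$ off $V.$

Let $\Sigma_v=\{(z,w):z\in J,\ |w|=e^{-v(z)}\}.$ For $\eta>0,$ say that $v$ has property
$(B_\eta)$ if for each $q\in\Sigma_v$ there is an entire function $f$ with
$$|f(q)|>1,\qquad|f|<3\mbox{ on }\overline{D_v},\qquad
|f|<1/2\mbox{ on }\overline{D_v}\setminus\B_2(q,\eta).$$
For fixed $f$ these inequalities persist under small changes of $q$ and small uniform changes of
$v.$ Since $\Sigma_v$ is compact, $(B_\eta)$ is an open condition on $v$ in the uniform norm.

Every finite sum $v=\sum_{j\in E}c_ju_j$ has property $(B_\eta)$ for all $\eta.$ Indeed, let
$q=(z_0,w_0)\in\Sigma_v.$ On $\Sigma_v,$ the function
$$\tfrac12e^{-(z-z_0)^2}\bigl(1+ww_0^{-1}e^{v(z)-v(z_0)}\bigr)$$
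peaks at $q$ and is a uniform limit of entire functions, by the Weierstrass theorem.
Approximating twice a high power of it, we get an entire function $f_0$ which satisfies the three
inequalities with $\Sigma_v$ in place of $\overline{D_v}.$ Choose a positive integer $l$ such that
all $lc_j,$ $j\in E,$ are integers, and set
$$\Gamma=w^l\prod_{j\in E}q_j^{lc_j}.$$
By \eqref{uj}, $|\Gamma|\le(|w|e^v)^l\le1$ on $\overline{D_v},$ and $|\Gamma|=1$ there exactly on
$\Sigma_v.$ Hence $f=f_0\Gamma^m$ works for large $m.$

We now choose $j_0<j_1<j_2<\dots$ and put $\kappa_j=(-1)^k$ for $j_k\le j<j_{k+1}.$ Let
$j_1=j_0+1.$ If $j_{k+1}$ has been chosen, let $v_k$ be the sum of the terms $c_ju_j$ with
$j<j_{k+1}$ and $\kappa_j=(-1)^k.$ Since $|c_ju_j|\ls j^32^{-j}$ on $\{\psi\le1\}$ for either
sign, we may take $j_{k+2}$ so large that $v_k$ keeps property $(B_{1/(k+1)})$ after the addition
of any collection of terms with $j\ge j_{k+2}.$

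All the remaining terms of sign $(-1)^k$ have $j\ge j_{k+2}.$ Hence both $u^+$ and $u^-$ have
property $(B_\eta)$ for every $\eta>0.$ By Bishop's criterion, the points of $\Sigma_{u^\pm}$ are
peak points of $D_{u^\pm}.$ The other boundary points of $D_{u^\pm}$ are strictly pseudoconvex, so
they are peak points by \cite{HS}.

Finally, let $\Pi^\pm=\{(z,w):\pm\Re z>-1\}.$ There $u^\mp=\Re H^\mp$ with $H^\mp$ holomorphic.
The automorphism $(z,w)\mapsto(z,we^{H^\mp(z)})$ of $\Pi^\pm$ maps $D\cap\Pi^\pm$ onto
$D_{u^\pm}\cap\Pi^\pm.$ So every point of $\partial D$ is a local peak point. At each boundary
point of $D_{u^\pm}\cap\Pi^\pm,$ either a peak function of $D_{u^\pm}$ or $e^{\mp z-1}$ has modulus
tending to $1.$ Thus these two domains are Carath\'eodory complete.\qed

\section{Proof of Theorem \ref{pos}}

We write $\L_\Psi$ for the Levi form of $\Psi,$ and $|\cdot|_\Psi$ for the dual norm on $1$-forms.
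Three classical results will be used.

\noindent(K) (Kohn \cite{Koh}; see \cite[Section 6.1]{CS}.) For every integer $l$ there is
$\lambda>0$ such that the Bergman projection and the canonical solution operator for $\db$ in
$L^2(D,e^{-\lambda|\xi|^2})$ are bounded in the Sobolev norms of orders $0,\dots,l.$

\noindent(H) (H\"ormander \cite{Hor}.) If $\Psi\in C^2(D)$ is strictly psh and $|\Psi|\ls1,$ then
the squared $L^2$-distance from $v\in L^2(D)$ to the holomorphic functions is
$\ls\int_D|\db v|_\Psi^2.$

\noindent(OT) (Ohsawa--Takegoshi \cite{OT}.) Holomorphic functions extend from a hyperplane
section of a bounded pseudoconvex domain with an $L^2$ bound, for any psh weight. The constant
depends only on the diameter.
\smallskip

{\it Catlin's coordinates.} Fix an integer $N\ge5$ and put $\g=1/(10N).$ Constants may depend on
$D$ and $N.$ Let $\rho$ be the signed distance to $\partial D,$ negative in $D,$ and let $\nu_p$ be
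the outer unit normal at $p\in\partial D.$ Take unitary coordinates centered at $p$ with
$\nu_p=(0,1).$ As in \cite[Section 1]{Cat}, a substitution
$$\Phi_p(z,w)=\Bigl(z,w+\sum_{l=2}^Nd_l(p)z^l\Bigr)$$
with bounded coefficients removes the pure terms of order at most $N$ in $z.$ Thus
\begin{equation}\label{nf}
\rho\circ\Phi_p=\Re w+\sum_{j,k\ge1,\ j+k\le N}a_{jk}(p)z^j\bar z^k+E_0(z)+\Re(wE_1(z,w)).
\end{equation}
Here $E_0$ and $E_1$ are smooth uniformly in $p,$ $E_0=O(|z|^{N+1}),$ and $E_1(0)=0.$ For small
$s>0$ set
$$\tau(p,s)=\min\Bigl\{s^{1/N},\ \min_{j,k}(s/|a_{jk}(p)|)^{1/(j+k)}\Bigr\}.$$
Then $\tau(p,s)\gs\sqrt s,$ and $\tau(p,s')\ge(s'/s)^{1/2}\tau(p,s)$ for $s'\le s.$

Let $q=p-s\nu_p.$ By \eqref{nf}, $\Phi_p$ maps the bidisc $\{|z|<c\tau(p,s),\ |w+s|<cs\}$ into
$D.$ Writing $X=(X_1,X_2)$ in the above unitary coordinates, we obtain
\begin{equation}\label{up}
K_D(q;X)\ls M(q;X):=\frac{|X_1|}{\tau(p,s)}+\frac{|X_2|}s,
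\end{equation}
\begin{equation}\label{mean}
|f(q)|\ls\frac{\|f\|_{L^2(D)}}{s\,\tau(p,s)},\qquad f\in\O(D).
\end{equation}
We shall prove that, for $q$ near $\partial D,$
\begin{equation}\label{main}
d_D(q)^{4/N}M(q;X)\ls C_D(q;X)\le K_D(q;X)\ls M(q;X).
\end{equation}
This implies the theorem, since $N$ is arbitrary and both metrics are comparable to $|X|$ on
compact subsets of $D.$
\smallskip

{\it The non-flat scales.} If $\tau(p,s)<s^{1/N},$ then at scale $s$ the boundary behaves as if
it were of finite type, and a local construction suffices. In the next lemma and its proof,
$a\la b$ means $a\le|\log s|^Cb,$ and $O(s^\infty)$ means $O(s^l)$ for every $l,$ uniformly in $p.$

\begin{lemma}\label{lem}
Let $s$ be small and $\tau=\tau(p,s)<s^{1/N}.$ Then

(a) $M(p-s\nu_p;X)\la C_D(p-s\nu_p;X).$

\noindent Moreover, there are $G\in\O(D,\D)$ and $\Psi\in C^2(D),$ with $|\Psi|\ls1$ and
$\L_\Psi(\cdot;X)\ge|X|^2,$ such that

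(b) $1\la|G(p-t\nu_p)|$ for $0<t\le s;$

(c) $|G|\ls s|\nabla G|+s$ on $D;$

(d) $|\partial G|_\Psi^2\le s^{\g/N}$ where $d_D\le s^{1+\g}.$
\end{lemma}

\begin{proof}
Put $A=(\log s)^2,$ $R=A^N,$ $L=R^{N+1},$ and
$$B_a=\{|z|<aR,\ |w|<aLR\}.$$
We work in the scaled coordinates given by $T(z,w)=\Phi_p(\tau z,sw).$ The derivatives of
$T^{-1}$ are bounded by powers of $1/s,$ so errors of size $O(s^\infty)$ remain so in the original
coordinates. By \eqref{nf},
$$s^{-1}\rho\circ T=\Re w+P(z)+E,\qquad\|E\|_{C^2(B_4)}\la s^{1/N}.$$
Here $P$ is a real polynomial of degree at most $N$ without harmonic terms, and its largest
coefficient has modulus $1.$ Over each $z$ with $|z|<4R$ there is a boundary point with
$|w|\ls R^N.$ The Levi condition at that point gives
$$\Delta P\ge-s^{5\g},\qquad|z|<4R.$$

We first correct $P$ by a bounded function, using a device familiar from the theory of Fock spaces
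(cf.~\cite{BO}). Let $1\le t\le s^{-\g},$ $0<r\le R,$ and $tr^2(r/R)^N\ge1.$ Then there is
$b\in C^2(\C)$ with
\begin{equation}\label{b}
|b|\ls1,\qquad|\nabla b|\ls1/r,\qquad\Delta(tP+b)\gs r^{-2}\ \mbox{ for }|z|<4R.
\end{equation}
Indeed, $\Delta P$ has degree at most $N$ and $\sup_\D|\Delta P|\gs1.$ So any disc of radius $r$
centered in $\{|z|<4R\}$ contains a disc of comparable radius on which $|\Delta P|\gs(r/R)^N.$
Hence the mean of $\mu=\min\{t|\Delta P|,r^{-2}\}$ over the former disc is $\gs r^{-2}.$ Let $k_r$
be the compactly supported radial function whose Laplacian is the normalized area measure of
$r\D$ minus the Dirac mass at $0.$ Then $\|k_r\|_{L^1}\ls r^2$ and $\|\nabla k_r\|_{L^1}\ls r.$
The function $b=k_r*\mu$ is $C^2,$ since $\mu$ is locally Lipschitz. For $|z|<4R$ we have
$\Delta b\ge cr^{-2}-\mu$ and $t\Delta P\ge\mu-2s^{4\g}.$ This proves \eqref{b}.

Take first $t=1$ and $r=R/A.$ Let $\chi:[0,\infty)\to[0,1]$ be smooth, with $\chi=0$ on $[0,1/2]$
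and $\chi=1$ on $[1,\infty).$ By \eqref{b}, the function $\vp=P+b-A\chi(|z|/R)$ is subharmonic on
$4R\D.$ By (OT) and rescaling, there is $g\in\O(4R\D)$ with $g(0)=1$ and
$\int|g|^2e^{-2\vp}\ls R^2.$ The mean value inequality on discs of radius $R^{-N}$ gives
$$|g|\ls Le^P\ \mbox{ for }|z|\le3R,\qquad|g|\ls Le^{P-A}\ \mbox{ for }3R/2\le|z|\le3R.$$
Set
$$h(z,w)=cL^{-1}g(z)\exp(w+w^2/L^2),\qquad\Omega=B_3\cap\{\Re w+P<1\}.$$
On $\Omega$ the function $y=1-\Re w-P$ satisfies $0<y\le4LR$ and $|\Re w|\le y+L.$ Therefore
$$P+\Re(w+w^2/L^2)\le5-y+4y^2/L^2-|w|^2/L^2\le5-|w|^2/L^2.$$
So, for a small constant $c,$ we have $|h|\le1/2$ on $\Omega,$ and $|h|\ls e^{-A}=O(s^\infty)$ on
$\Omega\setminus B_{3/2}.$ The bidiscs of radius $R^{-N}$ centered in
$T^{-1}(\overline D)\cap B_{5/2}$ lie in $\Omega.$ Hence on this set $|\nabla h|\la1,$ and off
$B_2$ all the derivatives of $h$ are $O(s^\infty).$

Let $\theta$ be a rescaled standard cutoff function, equal to $1$ on $B_2$ and supported in
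$B_{5/2}.$ We regard $\theta h^2$ and $\theta zh^2/(4R)$ as smooth functions on $\overline D.$
Their $\db$-derivatives are $O(s^\infty)$ in every Sobolev norm. By (K) and the Sobolev embedding,
there are $G,G_1\in\O(D,\D)$ with
$$G=\theta h^2+O(s^\infty),\qquad G_1=\theta zh^2/(4R)+O(s^\infty)\qquad
\mbox{in }C^1(\overline D).$$
Since $|h(0,w)|$ is comparable to $1/L$ for $-1\le w\le0,$ we get (b). The identity
$$\partial_w(h^2)=2(1+2w/L^2)h^2$$
gives (c), because $\partial/\partial w$ has length $s$ in the original coordinates. At the point
$(0,-1)$ the vector $X$ becomes $Y=(X_1/\tau,X_2/s),$ and
$$(zh^2)'Y=h^2Y_1,\qquad(h^2)'Y=2(1-2/L^2)h^2Y_2+2h\,\partial_zh\,Y_1.$$
Hence $|Y|\la|G'X|+|G_1'X|$ at $p-s\nu_p,$ which is (a).

To get (d), take a new $b$ from \eqref{b}, with $t=s^{-\g}$ and $r=Rt^{-1/(N+2)}.$ The function
$v=t(\Re w+P)+b$ is psh on $B_4,$ and $v=t\rho\circ T/s+O(1).$ Thus, within $B_4,$ we have $v\ls1$
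on $T^{-1}(D),$ and $|v|\ls1$ where $d_D\le s^{1+\g}.$ By \eqref{b} and $tr\ge1,$
$$|Y_1|^2\ls r^2\L_v(Y),\qquad|Y_2|\ls r|\partial v(Y)|+R^N|Y_1|.$$
The Levi form of $\Psi_0=|h|^2(1+e^v)$ is
$$\L_{\Psi_0}(Y)=|h'Y|^2+e^v\bigl(|h'Y+h\,\partial v(Y)|^2+|h|^2\L_v(Y)\bigr).$$
At the points of $T^{-1}(D)\cap B_{5/2}$ where $d_D\le s^{1+\g},$ it follows that
$$|(h^2)'Y|^2\la|h|^2|Y|^2\la s^{2\g/(N+2)}\L_{\Psi_0}(Y).$$
Let $\Psi=\theta\Psi_0+2|\xi|^2,$ where $\xi$ is the original variable. The terms of $\L_\Psi$
which involve derivatives of $\theta$ are $O(s^\infty).$ So
$\L_\Psi\ge\theta\L_{\Psi_0}+|X|^2,$ and (d) follows since $2/(N+2)>1/N.$
\end{proof}

{\it A function with large gradient.} At the remaining scales no local construction is available,
as Theorem \ref{ex} shows, and we use a weighted Bergman kernel instead. Let $q=p-\d\nu_p,$ with
$\d$ small. We claim that
\begin{equation}\label{grad}
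\sup\{|\nabla F(q)|:F\in\O(D,\D)\}\gs\d^{3/N-1}.
\end{equation}

Put $s=\d^{1-\g}.$ We may assume that the supremum in \eqref{grad} is less than $\d^{3/N-1}.$
Then, by (c), every function $G$ given by Lemma \ref{lem} for this $s$ and any boundary point
satisfies
\begin{equation}\label{Gq}
|G(q)|\le\d^\g.
\end{equation}

Let $k=8/\g^2$ and $l=4kN.$ Choose $\lambda$ in (K) for the orders up to $l+3.$ Denote by
$\|\cdot\|,$ $\langle\cdot,\cdot\rangle$ and $\Pi$ the corresponding weighted $L^2$ norm, scalar
product and Bergman projection. Let $\partial_\nu$ be the complex derivative in the fixed
direction $\nu_p.$ Define $f\in\O(D)\cap L^2(D)$ by
$$\langle F,f\rangle=\d^{k+1}\partial_\nu^kF(q),\qquad F\in\O(D)\cap L^2(D).$$

The function $p+\zeta\nu_p\mapsto\d/(\zeta-\d)^2$ has bounded $L^2$ norm on the section of $D$ by
the complex normal line at $p,$ because $|\zeta-\d|\ge\d$ there. Taking for $F$ its extension given
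by (OT), we get $\|f\|\gs1.$

For $\xi\in D,$ let $\omega_\xi$ be a rescaled standard radial bump function of integral $1,$
supported in $\B_2(\xi,d_D(\xi)/2).$ By the mean value property,
$\Pi(e^{\lambda|\cdot|^2}\omega_\xi)$ is the reproducing kernel at $\xi,$ and
$f=\pm\d^{k+1}\Pi(e^{\lambda|\cdot|^2}\db_\nu^{\,k}\omega_q).$ By (K) and the embedding
$W^{j+3}(D)\subset C^j(\overline D),$
\begin{equation}\label{sob}
1\ls\|f\|\ls\d^{-1},\qquad\|f\|_{C^l(\overline D)}\ls\d^{-l-4}.
\end{equation}
In the same way, the reproducing kernel at $\xi$ has $C^k$ norm $\ls d_D(\xi)^{-k-5}.$ Taking this
kernel for $F,$ we get $|f(\xi)|\ls\d^{k+1}d_D(\xi)^{-k-5}.$ In particular,
\begin{equation}\label{deep}
|f|\ls\d^4\quad\mbox{where }d_D\ge\d^{1-\g^2}=s^{1+\g}.
\end{equation}

The main point is the bound
\begin{equation}\label{sup}
\sup_D|f|\ls S:=\d^{-1-2/N}\|f\|.
\end{equation}
Consider first $\xi=p'-d\nu_{p'},$ where $p'\in\partial D$ and $\d^{1+\g}\le d\le s^{1+\g}.$ If
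$\tau(p',s)=s^{1/N},$ then $\tau(p',d)\ge\d^{\g+1/N},$ and \eqref{mean} gives $|f(\xi)|\ls S.$

If $\tau(p',s)<s^{1/N},$ take $G$ and $\Psi$ from Lemma \ref{lem} at $(p',s).$ We estimate
$$I_m=\|G^mf\|=\|\overline G^mf\|$$
by splitting $\overline G^mf$ into its holomorphic part and a minimal solution of a
$\db$-equation (cf.~\cite{BC}). Since $\d^j|\partial_\nu^jG(q)|\ls1$ and
$\d^j|\partial_\nu^jF(q)|\ls\d^{-2}\|F\|,$ the Leibniz rule and \eqref{Gq} give, for $m\ge k,$
$$|\langle F,\overline G^mf\rangle|=\d^{k+1}|\partial_\nu^k(G^mF)(q)|\ls\d^{\g(m-k)-1}\|F\|.$$
Thus $\|\Pi(\overline G^mf)\|\ls\d^3$ for $m\ge k+4/\g.$ On the other hand, by (H),
$$\|\overline G^mf-\Pi(\overline G^mf)\|^2\ls\int_D|G|^{2m-2}|f|^2|\partial G|_\Psi^2
\ls s^{\g/N}I_{m-1}^2+\d^6.$$
Here we used (d) where $d_D\le s^{1+\g};$ elsewhere we used \eqref{deep} and
$|\partial G|_\Psi\ls1/d_D.$ So
$$I_m\ls s^{\g/(2N)}I_{m-1}+\d^3,\qquad m\ge k+4/\g,$$
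with constants depending on $m.$ Since every $I_m$ is $\ls\d^{-1},$ we reach $I_m\ls\d^3$ for some
$m$ depending only on $N.$ The mean value inequality on $\B_2(\xi,d)$ gives
$|G(\xi)^mf(\xi)|\ls\d^{1-2\g}.$ By (b), $|f(\xi)|\ls1\ls S.$

Together with \eqref{deep}, this shows that $|f|\ls S$ wherever $d_D\ge\d^{1+\g}.$ If
$\xi=p'-d\nu_{p'}$ with $0<d<\d^{1+\g},$ we use the $l$-th finite difference along the normal. By
\eqref{sob},
$$|f(\xi)|\ls\max_{1\le j\le l}|f(\xi-j\d^{1+\g}\nu_{p'})|+\d^{(1+\g)l}\d^{-l-4}\ls S.$$
This proves \eqref{sup}.

Let $\vartheta=(k-1)/l\le1/(4N).$ The interpolation inequality for $C^j$ norms, with \eqref{sob},
\eqref{sup} and $S\gs1,$ shows that $F=\partial_\nu^{k-1}f$ satisfies
$$\sup_D|F|\ls S^{1-\vartheta}\d^{-(l+4)\vartheta}\ls\d^{-k-3/N}\|f\|.$$
By the definition of $f,$ we have $\partial_\nu F(q)=\d^{-k-1}\|f\|^2.$ Since $\|f\|\gs1,$ this
proves \eqref{grad}.
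\smallskip

{\it Conclusion.} Let $q=p-\d\nu_p.$ If $\tau(p,\d)<\d^{1/N},$ then \eqref{main} follows from
Lemma \ref{lem} (a). Otherwise $\tau(p,\d)=\d^{1/N},$ and by \eqref{up} every $F\in\O(D,\D)$ has
complex tangential derivative $O(\d^{-1/N})$ at $q.$ So the large derivative in \eqref{grad} is
the normal one, and
$$\d^{3/N-1}|X_2|\ls C_D(q;X)+\d^{-1/N}|X_1|.$$
Since $D$ is bounded, $|X|\ls C_D(q;X).$ Hence $M(q;X)\ls\d^{-4/N}C_D(q;X),$ which completes the
proof of \eqref{main}.\qed

\section{Further results}

\noindent{\it Proof of Proposition \ref{one}.} Take $u$ and $\beta$ as in Section 2, now with all
$\kappa_j=1.$ Let $p'=(1,-u(1))$ and
$$\rho(z,\zeta)=\Re\zeta+u(z)+\lambda\beta(|(z,\zeta)-p'|^2).$$
This function is psh, and strictly psh off $p'.$ It tends to $+\infty$ at infinity, because $u$ is
bounded below and $\beta$ grows at least linearly. Also $\rho(p')=0$ and $d\rho(p')\ne0.$ Apply
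Sard's theorem to $-(\Re\zeta+u)/\beta(|\cdot-p'|^2)$ on $\C^2\setminus\{p'\},$ and choose
$\lambda\in(0,1)$ such that $d\rho\ne0$ on $\{\rho=0\}.$ Let $D'$ be the component of $\{\rho<0\}$
with $p'$ in its boundary. It is strictly pseudoconvex off $p',$ hence $B$-regular, and so $p'$ is
a psh peak point \cite{S2}.

Let $U$ be a neighborhood of $p'$ and $F\in\O(D'\cap U,\D).$ We repeat the proof of \eqref{high}
with $z_0=1.$ Now $W$ has diameter $O(x_j),$ and $H'$ is bounded on $W$ uniformly in $j.$ So all
the discs used there are within distance $O(x_j)$ of $p'.$ On them the last term of $\rho$ is at
most $\beta(2x_j)\le2^{-j}$ for large $j,$ and hence they lie in $D'\cap U.$ The disc of radius
$\sqrt t-t$ used in Taylor's formula also lies in $D'\cap U,$ since $\beta(4t)<t$ for small $t.$
Thus the bound \eqref{first} holds for $C_{D'\cap U}$ at the points $p'-(0,t),$ and $p'$ is not a
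peak point of $D'\cap U.$\qed
\smallskip

The next corollary compares the metrics on the domain of Theorem \ref{ex}. It also shows that a
smoothly bounded pseudoconvex domain in $\C^2$ need not be uniformly squeezing (see \cite{FR} for
$\C^3$), and that the inequality $\sigma_{D\cap U}\ge e^{m\vp}\sigma_D$ of \cite{FN} has no
converse for such domains, even up to a constant.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{ex}, $A_D/K_D\to1$ at $p,$ uniformly in the direction, and
$\inf\sigma_{D\cap U}>0.$ However, for $z\in I$ near $p,$
$$\sigma_D(z)\le\frac{C_D(z;X)}{K_D(z;X)}\ls d_D(z)^{\eps(d_D(z))},$$
and the quotient tends to $0$ as $I\ni z\to p.$
\end{corollary}

\begin{proof}
A local peak point is a psh peak point, so \eqref{fn} holds at $p$ for $K_D$ and $A_D.$ By (ii) and
Lempert's theorem \cite{Lem}, $C_{D\cap U}=A_{D\cap U}=K_{D\cap U}.$ This gives the first
assertion, and $K_D(z;X)\gs1/d_D(z)$ on $I.$ Bounded convex domains are uniformly squeezing by
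\cite{KZ}. The rest follows from (iv), \eqref{first}, and the inequality $\sigma_DK_D\le C_D,$
which is immediate from the definitions.
\end{proof}

Finally, \eqref{fn} does hold for $C_D$ at local peak points, in any dimension, if the exponent is
multiplied by $\log(1/d_D).$ The proof is a quantitative form of the argument in \cite{Gra,HS}.

\begin{proposition}\label{loc}
Let $D\subset\C^n$ be a smoothly bounded pseudoconvex domain, and let $h$ be a local peak function
at $p\in\partial D.$ For every neighborhood $U$ of $p$ there is $m>0$ such that, for $z\in D$ near
$p$ and $X\in\C^n,$
$$C_D(z;X)\ge(1-d_D(z))\,|h(z)|^{m\log(1/d_D(z))}\,C_{D\cap U}(z;X).$$
\end{proposition}

\noindent{\it Remark.} By Theorem \ref{ex} (i) and (iv), $\log(1/d_D)$ cannot be replaced by any
function of $d_D$ which is $o(\log(1/d_D)).$

\begin{proof}
We may assume that $U=\B_n(p,4r),$ where $r$ is so small that $h$ is a peak function for $D\cap U$
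and the following holds: if $\xi\in\overline D\cap\B_n(p,3r)$ and $t>0$ is small, then
$\B_n(\xi-t\nu_p,t/2)\subset D\cap U.$ Let $\chi$ be a cutoff function, equal to $1$ on
$\B_n(p,2r)$ and supported in $\B_n(p,3r).$

Put $\d=d_D(z)$ and $k=\lfloor m\log(1/\d)\rfloor.$ Let $f$ be extremal for $C_{D\cap U}(z;X),$
with $f(z)=0,$ and set
$$g(\xi)=(fh^k)(\xi-\d^4\nu_p).$$
Since $|h|\le e^{-c}$ off $\B_n(p,r),$ the Cauchy inequalities give
$$\|g\,\db\chi\|_{W^{n+2}(D)}\ls\d^{-4(n+2)}e^{-ck}\ls\d^2$$
if $m$ is large. By (K), there is $F\in\O(D)$ with $F=\chi g+O(\d^2)$ in $C^1(\overline D).$ Then
$$\sup_D|F|\le1+O(\d^2),\qquad F'(z)X=h(z)^kf'(z)X+O(\d^2)|X|.$$
For $z$ near $p$ we have $|h(z)|^k\ge\sqrt\d$ and $|f'(z)X|\gs|X|.$ Hence
$$C_D(z;X)\ge(1-O(\d^{3/2}))|h(z)|^kC_{D\cap U}(z;X),$$
and the assertion follows.
\end{proof}

\end{document}
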